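\documentclass[11pt]{amsart}

\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb, amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}

\def\IR{\mathbb R}
\def\IC{\mathbb C}
\def\IZ{\mathbb Z}
\def\eps{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}

\title[Stabilization of the maximal eigenvalues]{Stabilization of the maximal Laplace eigenvalues on closed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every closed surface the supremum of the $k$-th Laplace eigenvalue, normalized by area, equals $8\pi k$ plus a constant for all large $k$.
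For all these $k$ it is realized by one fixed finite collection of minimal surfaces in spheres, together with round two-spheres.
\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,g)$ be a closed connected Riemannian surface. We list the eigenvalues of its Laplacian with multiplicity,
\[
0=\lambda_0<\lambda_1(\Sigma,g)\le\lambda_2(\Sigma,g)\le\dots,
\]
and put $\bar\lambda_k(\Sigma,g)=\lambda_k(\Sigma,g)\area(\Sigma,g)$.
The isoperimetric problem going back to Hersch \cite{He} and Yang--Yau \cite{YY} asks for the numbers
\[
\Lambda_k(\Sigma,c)=\sup_{g\in c}\bar\lambda_k(\Sigma,g),\qquad
\Lambda_k(\Sigma)=\sup_c\Lambda_k(\Sigma,c),
\]
where $c$ runs over the conformal classes, and for the geometries that realize them.
These numbers are finite by Korevaar's theorem \cite{Ko}.
When we speak of a \emph{maximizer}, we allow metrics $fh$, where $h$ is a smooth metric and $f\ge0$ is a smooth function with finitely many zeros.
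Maximizers for $\Lambda_k(\Sigma)$ are induced by branched minimal immersions into spheres \cite{Na,EI}.

\smallskip

For $k=1$ the existence problem is settled.
Petrides \cite{Pe1} and Matthiesen--Siffert \cite{MS} reduced it to strict inequalities between different topological types, and these were proved in \cite{Pe3,KPS}.

For $k\ge2$ there is a new competitor. By attaching a round sphere, Colbois and El Soufi \cite{CE} showed that
\begin{equation}\label{CE}
\Lambda_k(\Sigma,c)\ge\Lambda_{k-1}(\Sigma,c)+8\pi\qquad\text{for all }k\ge1.
\end{equation}
Within a conformal class this is the only obstruction to existence.

\begin{theorem}[{\cite{Pe1,Pe2,NS}, see \cite[Theorem 1.1]{KNPP2}}]\label{existence}
If $k=1$, or if the inequality \eqref{CE} is strict, then there is a maximizer for $\Lambda_k(\Sigma,c)$.
\end{theorem}

On two surfaces, attaching spheres is known to be optimal from the start.

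\begin{theorem}[\cite{KNPP1,Ka}]\label{sphere}
For all $k\ge1$ we have $\Lambda_k(\Sph^2)=8\pi k$ and $\Lambda_k(\IR P^2)=8\pi k+4\pi$.
\end{theorem}

Kao, Lai and Osting \cite{KLO} conjectured the same behaviour for the torus, and Pigazzini \cite{Pi} recently gave a proof for $k=2$.
For an orientable surface of genus $\gamma$, the explicit upper bound of \cite{KNPP2} is $8\pi k\lfloor(\gamma+3)/2\rfloor$.
The pattern of Theorem \ref{sphere} cannot hold for all $k$ in general: in genus two, a pair of equilateral tori shows that $\Lambda_2>\Lambda_1+8\pi$, see \cite{KNPP2}.

\smallskip

We show that on every closed surface the pattern holds from some index on.

\begin{theorem}\label{main}
Let $\Sigma$ be a closed surface, orientable or not. Then
\[
\Lambda_k(\Sigma)=\Lambda_{k-1}(\Sigma)+8\pi
\]
for all but finitely many $k$.
More precisely, if $\Sigma$ is not a sphere, then there are a decomposition $\Sigma=\Sigma_1\#\dots\#\Sigma_s$ into closed surfaces other than the sphere, integers $k_j\ge1$, and maximizers $g_j$ for $\Lambda_{k_j}(\Sigma_j)$, such that
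\[
\Lambda_k(\Sigma)=\sum_{j=1}^s\bar\lambda_{k_j}(\Sigma_j,g_j)+8\pi(k-k_0)
\qquad\text{for all }k\ge k_0:=k_1+\dots+k_s.
\]
\end{theorem}

Thus finitely many minimal surfaces, which together carry all the topology of $\Sigma$, solve the problem for all high eigenvalues at once.
The proof does not identify these surfaces and gives no bound on $k_0$. In particular, it does not decide the conjecture of \cite{KLO}.

\smallskip

The proof of Theorem \ref{sphere} uses the twistor description of harmonic two-spheres, through work of Ejiri \cite{Ej}. No such description is available for general harmonic maps in higher genus.
We replace it by an a priori estimate that depends neither on $k$, nor on the topology, nor on the conformal class.
We write $D_r\subset\IC$ for the open disc of radius $r$ about the origin.

\begin{theorem}\label{local}
There is a universal constant $C$ with the following property.
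If $g$ is a maximizer for $\Lambda_k(\Sigma,c)$ and $\iota\colon D_1\to\Sigma$ is a conformal embedding, then
\[
\lambda_k(\Sigma,g)\area_g(\iota(D_{1/2}))\le C.
\]
\end{theorem}

As in \cite{Pe1,MS}, we then study a sequence of conformal maximizers whose conformal classes may degenerate.
For fixed $k$, a long collar contains a neck of small energy by the pigeonhole principle, and one can cut there; see also \cite{Pe2,KM}.
In our situation $k$ may grow in proportion to the length of the collar, so this argument is not available.
We show that necks exist nevertheless.

\smallskip

\textbf{Outline.}
In Section \ref{sec-pot} we pass to Schr\"odinger operators and derive a local upper bound for the index of a maximizer.
In Section \ref{sec-trace} we prove a matching lower bound for harmonic maps, with a remainder term.
The two bounds are compared on discs in Section \ref{sec-disc}, which gives Theorem \ref{local}, and on cylinders in Section \ref{sec-neck}.
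Theorem \ref{main} is proved in Section \ref{sec-max}.
Appendix \ref{app} contains a compactness statement that is uniform in the dimension of the target.

\section{Cutting and pasting potentials}\label{sec-pot}

In this section we use the reformulation of the problem due to Nadirashvili--Sire and Grigor'yan--Nadirashvili--Sire \cite{NS,GNS}.
Our sign convention is $\Delta=\partial_x^2+\partial_y^2$.
For a potential $W$ we put
\[
Q_W(u)=\int|du|^2-W|u|^2.
\]
Potentials are regarded as densities, so that $Q_W$ and $\int W$ depend only on the conformal class of the background metric.
For an open set $\Omega$, the \emph{index} $N_W(\Omega)$ is the largest dimension of a subspace of $H^1_0(\Omega)$ on which $Q_W$ is negative definite.
It can be computed with real or with complex functions, and it is superadditive for disjoint sets.
Given a closed surface $(\Sigma,c)$ and a metric $h\in c$, let
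\[
\cW_k=\{W\in L^2(\Sigma):N_W(\Sigma)\le k\}.
\]
This set is weakly closed, since negativity on a fixed finite dimensional space of smooth functions is a weakly open condition.

\begin{lemma}\label{multiplier}
Suppose that $W$ maximizes a functional on $\cW_k$, and that the G\^ateaux derivative of this functional at $W$ is $w\mapsto\int\ell w$ with $\ell\in L^2$.
Then $\ell=|u|^2$ for some $n$ and some solution $u\colon\Sigma\to\IR^n$ of $\Delta u+Wu=0$.
\end{lemma}

\begin{proof}
Let $w\in L^2$ satisfy $\int wv^2\le0$ for all $v\in\ker(\Delta+W)$, and let $\eps>0$.
By first order perturbation theory, the zero eigenvalues of $-\Delta-W$ become positive when $W$ is replaced by $W+s(w-\eps)$ with small $s>0$.
These potentials therefore lie in $\cW_k$, and letting $\eps\to0$ we get $\int\ell w\le0$.
By the Hahn--Banach theorem, $\ell$ lies in the closure of the convex cone generated by the functions $v^2$.
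This cone is finite dimensional and has a compact base, so it is closed.
\end{proof}

The next lemma is essentially contained in \cite{GNS,KNPP2}.
We give a short proof using a Ginzburg--Landau penalization, a tool used for this problem in \cite{KS}.

\begin{lemma}\label{signed}
Every $W\in\cW_k$ satisfies $\int W\le\Lambda_k(\Sigma,c)$.
If $fh$ is a maximizer for $\Lambda_k(\Sigma,c)$, then $V=\lambda_k(\Sigma,fh)f$ is the energy density $|d\Phi|^2$ of a smooth harmonic map $\Phi$ into a unit sphere.
\end{lemma}

\begin{proof}
For $\tau>0$, let $W_\tau$ maximize $\int W-\frac\tau2\int W^2$ on $\cW_k$.
By Lemma \ref{multiplier}, we have $1-\tau W_\tau=|u|^2$ with $\Delta u+W_\tau u=0$. In particular, $u$ and $W_\tau$ are smooth.
We have
\begin{equation}\label{modulus}
\tfrac12\Delta|u|^2=|du|^2-W_\tau|u|^2,
\end{equation}
so $W_\tau\ge0$ at a positive maximum of $|u|$.
Hence $|u|\le1$ and $W_\tau\ge0$ everywhere.
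If $W_\tau\not\equiv0$, the $k$-th eigenvalue of $(W_\tau+\eps)h$ converges as $\eps\to0$ to that of the weight $W_\tau$, which is at least $1$.
Thus $\int W_\tau\le\Lambda_k(\Sigma,c)$, and the first assertion follows by letting $\tau\to0$.

The potential $V$ lies in $\cW_k$ and maximizes $\int W$ there.
Lemma \ref{multiplier} with $\ell=1$ gives a map $\Phi$ with $|\Phi|=1$ and $\Delta\Phi+V\Phi=0$, and then $V=|d\Phi|^2$.
\end{proof}

A \emph{cut-off} on $\Omega$ is a Lipschitz function $\chi\colon\Omega\to[0,1]$ with compact support.

\begin{lemma}\label{cut}
Let $V\ge0$ be a locally bounded potential on an open subset $\Omega$ of a closed surface $(\Sigma,c)$. Let $\chi$ be a cut-off on $\Omega$, and let $n=N_V(\{\chi>0\})$.
Then the potential
\[
V_\chi=\sin^2(\pi\chi/2)\,V-\tfrac{\pi^2}4|d\chi|^2,
\]
extended by zero, lies in $\cW_n$. In particular,
\[
\int_{\{\chi=1\}}V\le\Lambda_n(\Sigma,c)+3\int|d\chi|^2.
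\]
\end{lemma}

\begin{proof}
With $a=\sin(\pi\chi/2)$ and $b=\cos(\pi\chi/2)$, the IMS localization formula reads
$Q_{V_\chi}(u)=Q_V(au)+\int|d(bu)|^2$.
This gives the first claim, and Lemma \ref{signed} gives the second.
\end{proof}

Take almost optimal potentials on two surfaces $\Sigma_1$ and $\Sigma_2$, together with logarithmic cut-offs that vanish on small discs.
The complements of these discs embed conformally and disjointly into $\Sigma_1\#\Sigma_2$, for a suitable conformal class.
Lemma \ref{cut} therefore yields the well known inequality
\begin{equation}\label{glue}
\Lambda_{k+l}(\Sigma_1\#\Sigma_2)\ge\Lambda_k(\Sigma_1)+\Lambda_l(\Sigma_2).
\end{equation}

We call a locally bounded potential $V\ge0$ on $\Omega$ \emph{admissible} if
\begin{equation}\label{adm}
8\pi N_V(U)\le\int_{\{\chi>0\}}V+3\int|d\chi|^2
\end{equation}
for every cut-off $\chi$ on $\Omega$ and every open set $U\subset\{\chi=1\}$.
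A harmonic map is admissible if its energy density is.
This notion is conformally invariant, passes to open subsets, and does not involve $k$.

\begin{lemma}\label{maxadm}
The harmonic map associated with a maximizer for $\Lambda_k(\Sigma,c)$ is admissible.
\end{lemma}

\begin{proof}
If $j=N_V(U)$, then $N_V(\{\chi<1\})\le k-j$.
We apply Lemma \ref{cut} to $1-\chi$ and use \eqref{CE} to get
\[
\int_{\{\chi=0\}}V-3\int|d\chi|^2\le\Lambda_{k-j}(\Sigma,c)\le\Lambda_k(\Sigma,c)-8\pi j=\int_\Sigma V-8\pi j.\qedhere
\]
\end{proof}

\section{Bounding the index of harmonic maps from below}\label{sec-trace}

In this section we prove an inequality opposite to \eqref{adm}.
From now on, a \emph{harmonic map} is a smooth map $\Phi$ into the unit sphere of a separable real Hilbert space $E$ such that $\Delta\Phi+V\Phi=0$, where $V=|d\Phi|^2$.
We write $\mu$ for the measure with density $V$.
No constant below depends on $E$.
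Inner products $(\cdot,\cdot)$ are extended complex bilinearly.

\smallskip

We use the circle of flat connections attached to a harmonic map \cite{Uh}.
For any map $\Phi$ into the unit sphere, define a one-form $A$ with values in skew operators by
$Av=(v,\Phi)d\Phi-(v,d\Phi)\Phi$.
It interchanges $\IR\Phi$ and $\Phi^\perp$, while the connection $\nabla=d-A$ preserves them.
Given a function $\rho>0$ and an angle $\theta$, consider the orthogonal connection
\begin{equation}\label{conn}
d_\theta=\nabla+\cos\theta\,A-\sin\theta\,\rho^2*A.
\end{equation}
If $u=\rho\Phi$ solves an equation $\Delta u+Wu=0$, then $d(\rho^2*A)=0$.
Since $dA=2A\wedge A$, $*A\wedge*A=A\wedge A$ and $A\wedge*A=-*A\wedge A$, the curvature of $d_\theta$ is then
\begin{equation}\label{curv}
(\rho^4-1)\sin^2\theta\;A\wedge A.
\end{equation}
For a harmonic map we take $\rho=1$. The connections
$d_\theta=\nabla+e^{i\theta}A_zdz+e^{-i\theta}A_{\bar z}d\bar z$
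are then flat.
We say that $\Phi$ has \emph{trivial holonomy} if all of them do. This is automatic on a disc.

The following construction is a real form of the Grassmannian model \cite{Se}.

\begin{lemma}\label{lift}
Let $\Phi$ be a harmonic map with trivial holonomy on a planar domain.
Then there are a real Hilbert space $H$, a smooth map $\Theta$ into its unit sphere, and a smooth family $P$ of orthogonal projections of $H^\IC$ with the following properties.
The space $H^\IC$ is the orthogonal sum of $\IC\Theta$ and the ranges of $P$ and $\bar P$.
The vectors $\Theta_z$ and $\Theta_{zz}$ lie in the range of $P$. Moreover,
\begin{gather*}
|d\Theta|^2=V,\qquad \Delta\Theta=-V\Theta,\qquad |D^2\Theta|=|D^2\Phi|,\\
P_zv=-(v,\Theta)\Theta_z,\qquad P_{\bar z}v=-(v,\Theta_{\bar z})\Theta.
\end{gather*}
\end{lemma}

\begin{proof}
Choose orthogonal operators $F_\theta(z)$, equal to the identity at a base point, such that $d\circ F_\theta=F_\theta\circ d_\theta$.
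In $L^2(\Sph^1,\frac{d\theta}{2\pi};E^\IC)$ let $H_j(z)$ consist of the functions $e^{ij\theta}F_\theta(z)v$, where $v\in\IC\Phi(z)$ if $j$ is even and $v\perp\Phi(z)$ if $j$ is odd.
These spaces are mutually orthogonal, and $\bar H_j=H_{-j}$.
We have
\[
\partial_z(e^{ij\theta}F_\theta v)=e^{ij\theta}F_\theta\nabla_zv+e^{i(j+1)\theta}F_\theta A_zv.
\]
So $\partial_z$ maps sections of $H_j$ to sections of $H_j\oplus H_{j+1}$, and $\partial_{\bar z}$ maps them to sections of $H_j\oplus H_{j-1}$.
Hence $\bigoplus_jH_j(z)$ does not depend on $z$. We let $H$ be its real part.

Put $\Theta=F_\theta\Phi$, and let $P$ be the projection onto $\bigoplus_{j\ge1}H_j$.
Then $\Theta_z=e^{i\theta}F_\theta\Phi_z$. Differentiating once more and using $\nabla_{\bar z}\Phi_z=0$ gives the assertions on $\Theta$.
The operator $P_z$ vanishes on the range of $P$, since $\partial_z$ preserves sections of this range.
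For a section $s$ of $\ker P$ we have $P_zs=-Ps_z=-(s,\Theta)\Theta_z$.
The formula for $P_{\bar z}$ follows by taking adjoints.
\end{proof}

The range of $P$ is isotropic, so $\Theta$ is weakly conformal.
If $\Phi$ is not constant, then $V>0$ almost everywhere by Lemma \ref{limit}(ii), applied to a constant sequence. We put $\omega=d\Theta/\sqrt V$, which is an $H$-valued one-form of unit length.

\begin{lemma}\label{form}
For every smooth $H$-valued function $h$ with compact support,
\[
Q_V\big((h,\Theta)\big)\le\int|dh|^2-2(dh,\omega)^2.
\]
\end{lemma}

\begin{proof}
The operator $J=i(P-\bar P)$ is real and skew. It vanishes on $\Theta$, it is a complex structure on $\Theta^\perp$, and $J\Theta_x=\Theta_y$.
By Lemma \ref{lift},
\[
J_xv=(v,\Theta_y)\Theta-(v,\Theta)\Theta_y,\qquad
J_yv=(v,\Theta)\Theta_x-(v,\Theta_x)\Theta.
\]
Put $u=(h,\Theta)$, $p=(dh,\Theta)$ and $q=(h,d\Theta)$. Then $du=p+q$ and $\operatorname{div}q=(dh,d\Theta)-Vu$.
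The integral of $\partial_x(Jh,h_y)-\partial_y(Jh,h_x)$ vanishes, so
\[
2\int(Jh_x,h_y)=\int u\,(dh,d\Theta)-p\cdot q=\int Vu^2-(2p+q)\cdot q=\int|p|^2-Q_V(u).
\]
Writing $h_y^\perp$ for the component of $h_y$ in $\Theta^\perp$, we obtain
\[
Q_V(u)=\int|dh|^2-|Jh_x+h_y^\perp|^2.
\]
Finally, $(Jh_x+h_y^\perp,\Theta_y)=(dh,d\Theta)$ and $|\Theta_y|^2=V/2$, so the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We next describe the remainder term.
Let $U\subset\IC$ be a bounded connected domain with smooth boundary such that $V>0$ on $\bar U$. Put
\[
\kappa_U(\Phi)=\frac{\sup_UV}{\inf_UV}\Big(1+\frac{\diam(U)^2\sup_U|D^2\Phi|^2}{\inf_UV}\Big).
\]
A finite, absolutely continuous measure $\nu\ge0$ on an open set $\Omega'$ is a \emph{defect measure} for $\Phi$ if
\begin{equation}\label{defect}
\mu(U)\le8\pi+C_U\,\kappa_U(\Phi)\,\nu(U)
\end{equation}
for all such $U\Subset\Omega'$.
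Here $C_U$ is the constant produced by the next proof. It depends only on $U$ up to translations and dilations, so the notion is invariant under these.

Let $b_\Omega$ be the Bergman kernel of $\Omega$ on the diagonal. That is, $b_\Omega=\sum|f_n|^2$ for an orthonormal basis $(f_n)$ of the holomorphic functions in $L^2(\Omega)$.

\begin{prop}\label{trace}
Let $\Omega\subset\IC$ be a disc or an annulus, and let $\Omega'\Subset\Omega$ be open.
Let $\Phi$ be harmonic with trivial holonomy in a neighbourhood of $\bar\Omega$.
Then $\Phi$ has a defect measure $\nu$ on $\Omega'$ with
\[
0\le\nu(\Omega')\le N_V(\Omega)-\frac{\mu(\Omega')}{8\pi}+2\int_{\Omega'}b_\Omega.
\]
\end{prop}

\begin{proof}
We may assume that $\Phi$ is not constant.
Let $\Pi$ be the orthogonal projection of the $H$-valued $L^2$ one-forms on $\Omega$ onto $\{dh:h\in H^1_0(\Omega,H)\}$.
Extending functions by zero, we define a self-adjoint contraction $K$ on $L^2(\Omega')$ by
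\[
K\psi=\big(\omega,(2\Pi-1)(\psi\omega)\big)\big|_{\Omega'}.
\]

\emph{Step 1: The kernel of $K$.}
The projection $\Pi$ is given by the mixed second derivatives of the Dirichlet Green function $-\frac1{2\pi}\log|z-w|+G(z,w)$, where $G$ is smooth.
The logarithm contributes one half of the identity to $\Pi$, plus the principal value kernel $(\delta_{ab}-2n_an_b)/(2\pi|z-w|^2)$, where $n=(z-w)/|z-w|$.
Hence $K$ has the kernel
\[
K(z,w)=-\frac4{\pi\sqrt{V(z)V(w)}}\operatorname{Re}\frac{(\Theta_z(z),\Theta_z(w))}{(\bar z-\bar w)^2}
+2\sum_{a,b=1}^2\frac{\partial^2G}{\partial z_a\partial w_b}\,(\omega_a(z),\omega_b(w)).
\]
If $v$ lies in the range of $\bar P(w)$, then $z\mapsto P(z)v$ vanishes to second order at $w$ by Lemma \ref{lift}.
Taking $v=\Theta_{\bar z}(w)$ gives
\[
|(\Theta_z(z),\Theta_z(w))|\le C_\Phi|z-w|^2\sqrt{V(z)V(w)}.
\]
So the kernel is bounded, and $K$ is compact.

The span of $\Theta_z$ and $\Theta_{zz}$ is isotropic and orthogonal to $\Theta_{z\bar z}=-V\Theta/4$.
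With $v=\Theta_z(z)-\Theta_z(w)$, Taylor expansion therefore gives
\[
(\Theta_z(z),\Theta_z(w))=-\tfrac12(v,v)=-\frac{V(w)^2}{32}(\bar z-\bar w)^2+O(|z-w|^3).
\]
Thus the kernel is continuous wherever $V(z)V(w)>0$, including on the diagonal.
There we have $(\omega_a,\omega_b)=\delta_{ab}/2$.
The Bergman--Schiffer formula \cite{BeS} states that $4\partial_z\partial_{\bar w}G=-b_\Omega$ on the diagonal. We conclude that
\begin{equation}\label{diag}
K(z,z)=\frac{V(z)}{8\pi}-b_\Omega(z).
\end{equation}

\emph{Step 2: The positive eigenvalues.}
Let $\psi\ne0$ be a linear combination of eigenfunctions of $K$ with positive eigenvalues, and write $\Pi(\psi\omega)=dh$.
Then $(dh,\omega)=\frac{1+K}2\psi$ on $\Omega'$, and $\|dh\|^2=\langle\frac{1+K}2\psi,\psi\rangle$.
By Lemma \ref{form},
\[
Q_V\big((h,\Theta)\big)\le\big\langle\tfrac{1+K}2\psi,\psi\big\rangle-2\big\|\tfrac{1+K}2\psi\big\|^2
=-\big\langle K\tfrac{1+K}2\psi,\psi\big\rangle<0.
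\]
So $K$ has $n\le N_V(\Omega)$ positive eigenvalues $\alpha_j\le1$. Let $\psi_j$ be corresponding orthonormal eigenfunctions.
They are continuous on $\{V>0\}$.
The operator $K-\sum\alpha_j\psi_j\otimes\psi_j$ is non-positive, so its kernel is non-positive on the diagonal over $\{V>0\}$.
By \eqref{diag},
\begin{equation}\label{mercer}
\sum_j\alpha_j\psi_j^2\ge\frac V{8\pi}-b_\Omega\qquad\text{almost everywhere in }\Omega'.
\end{equation}
The forms $\zeta_j=(1-\Pi)(\psi_j\omega)$ satisfy $2\|\zeta_j\|^2=1-\alpha_j$.
We let $\nu$ be the measure on $\Omega'$ with density $b_\Omega+2\sum|\zeta_j|^2$.
Integrating \eqref{mercer} gives the asserted bound on $\nu(\Omega')$.

\emph{Step 3: $\nu$ is a defect measure.}
Let $U$ be as in \eqref{defect} and put $\phi_j=\psi_j/\sqrt V$.
For $\xi\in H^1_0(U,\IR^2)$, let $h'=\frac2V(\xi_2\Theta_x-\xi_1\Theta_y)$.
By conformality,
\[
(\Theta_x,h'_y)-(\Theta_y,h'_x)=\partial_y(\Theta_x,h')-\partial_x(\Theta_y,h')=\operatorname{div}\xi.
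\]
Since $\zeta_j-\phi_jd\Theta$ is exact, this gives
\[
\Big|\int_U\phi_j\operatorname{div}\xi\Big|^2\le\|\zeta_j\|^2_{L^2(U)}\|dh'\|^2
\le C\,\frac{\kappa_U(\Phi)}{\sup_UV}\,\|\zeta_j\|^2_{L^2(U)}\|D\xi\|^2.
\]
Every $f\in L^2(U)$ with mean zero is the divergence of some $\xi\in H_0^1(U,\IR^2)$ with $\|D\xi\|\le B_U\|f\|$, where $B_U$ is scale invariant \cite{Bo}.
We apply this to $\phi_j$ minus its mean.
It follows that the squared distance in $L^2(U)$ from $\psi_j$ to the line spanned by $\sqrt V$ is at most $CB_U^2\kappa_U(\Phi)\|\zeta_j\|^2_{L^2(U)}$.
By Bessel's inequality,
\[
\sum_j\int_U\psi_j^2\le\sum_j\frac{\big(\int_U\psi_j\sqrt V\big)^2}{\mu(U)}+CB_U^2\kappa_U(\Phi)\nu(U)
\le1+CB_U^2\kappa_U(\Phi)\nu(U).
\]
Together with \eqref{mercer}, this is \eqref{defect} with $C_U=8\pi(1+CB_U^2)$.
\end{proof}

\section{The area estimate on discs}\label{sec-disc}

In this section we prove the following proposition. By Lemmas \ref{signed} and \ref{maxadm}, it implies Theorem \ref{local}.

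\begin{prop}\label{disc}
There is a universal constant $C$ such that $\mu(D_{1/2})\le C$ for every admissible harmonic map on $D_1$.
\end{prop}

We begin by comparing the two index bounds.
Let $\Phi$ be admissible near $\bar D_s$, let $0<r<s$, and put $R=\sqrt{rs}$.
Then
\[
\int_{D_r}b_{D_R}=\frac{r}{s-r}\le\frac1{\log(s/r)}.
\]
We use Proposition \ref{trace}, and \eqref{adm} with a logarithmic cut-off, to get
\begin{equation}\label{pinch}
\frac{\mu(D_r)}{8\pi}-\frac2{\log(s/r)}\le N_V(D_R)\le\frac{\mu(D_s)}{8\pi}+\frac2{\log(s/r)}.
\end{equation}
Moreover, $\Phi$ has a defect measure $\nu$ on $D_r$ with
\begin{equation}\label{discdefect}
\nu(D_r)\le\mu(D_s\setminus D_r)+\frac4{\log(s/r)}.
\end{equation}

Let $X\subset\IC$ be a domain.
Consider admissible harmonic maps $\Phi_i$ whose domains contain each compact subset of $X$ for large $i$, and whose measures $\mu_i$ are locally bounded on $X$.
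By Lemma \ref{limit}, a subsequence of the $\mu_i$ converges to a measure
\[
\mu=V+\sum_{p\in\cS}m_p\delta_p.
\]
We call $\mu$ an \emph{admissible limit} on $X$, and $V$ its regular part.

\begin{lemma}\label{basic}
The regular part $V$ of an admissible limit is admissible, and each $m_p$ is a multiple of $8\pi$.
If the $\Phi_i$ have defect measures that tend to zero on each compact subset of $X$, then $\int_XV\le8\pi$.
\end{lemma}

\begin{proof}
Points have zero capacity and $V$ is locally bounded.
So in \eqref{adm} we may assume that the negative subspace is supported away from $\cS$. Up to an arbitrarily small error, we may assume the same for $\chi$.
Then \eqref{adm} passes to the limit.

The second claim follows from \eqref{pinch} on small discs about $p$ with $s/r$ large, because the index is an integer.

For the last claim, exhaust the connected open set $\{V>0\}\setminus\cS$ by smooth connected domains $U$.
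For each of them $\kappa_U(\Phi_i)$ is bounded, so \eqref{defect} gives $\int_UV\le8\pi$.
\end{proof}

The next lemma says that a bubble cannot coexist with further energy. The reason is that their interaction creates an additional negative direction.

\begin{lemma}\label{two}
Let $\mu$ be an admissible limit on $X=\IC$ or $X=\IC\setminus\{0\}$.
If $\int_XV\le8\pi$ and $m_p=8\pi$ for all $p\in\cS$, then $\mu(X)\le8\pi$.
\end{lemma}

\begin{proof}
We first record an identity.
For any harmonic map $\Phi$ with energy density $V$, and complex functions $G,\phi$ with compact support,
\begin{equation}\label{laplace}
Q_V(G)=\int4\big|G_{\bar z}-\tfrac14\phi V\big|^2+V|\phi_{\bar z}|^2-4\big|G\Phi_z+(\phi\Phi_z)_z\big|^2.
\end{equation}
Indeed, $4((\phi\Phi_z)_z,\Phi_{\bar z})=(\phi V)_z$, so the mixed terms add up to $-2\operatorname{Re}(G\bar\phi V)_{\bar z}$, which integrates to zero.
The terms that are quadratic in $\phi$ cancel because
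\[
4\int|(\phi\Phi_z)_z|^2=4\int|(\phi\Phi_z)_{\bar z}|^2=\int V|\phi_{\bar z}|^2+\tfrac14V^2|\phi|^2.
\]

Now suppose that $\mu(X)>8\pi$.
Then either $V\not\equiv0$ and there is a point $p\in\cS$, or $V\equiv0$ and there are two points $p,q\in\cS$.
Let $X_0$ be obtained from $X$ by removing all other points of $\cS$.
Then $\mu(X_0)\le16\pi$.
The complement of $X_0$ in the Riemann sphere is compact and countable, so it has zero capacity.
Hence \eqref{adm} shows that, for each $\Omega\Subset X_0$, we have $N_{V_i}(\Omega)\le2$ for large $i$.
We will find three negative directions.

For small $\eps>0$, let $\beta$ be a smooth cut-off on the $\eps$-disc about $p$ that is radial, equals $1$ near $p$, and satisfies $\|d\beta\|_{L^2}\le\eps$.
Let $\chi$ be a smooth cut-off on $X_0$ with $\|d\chi\|_{L^2}\le\eps$, such that the interiors of the sets $\{\chi=1\}$ exhaust $X_0$ as $\eps\to0$.
Below, $o(1)$ refers to letting first $i\to\infty$ and then $\eps\to0$.
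We write $Q_i=Q_{V_i}$, and
\[
B_i(f,f')=\int4f_{\bar z}f'_z-V_iff'
\]
for the associated symmetric complex bilinear form.

Let $g_i$ be the convolution of $\beta V_i$ with $1/(4\pi z)$, so that $\partial_{\bar z}g_i=\beta V_i/4$.
Put $g=2/(z-p)$.
Away from $p$, the $g_i$ converge locally in $C^1$ to the sum of $g$ and the convolution of $\beta V$ with $1/(4\pi z)$. The latter is uniformly $O(\eps)$.
By symmetrization, every $C^1$ function $f$ satisfies
\begin{equation}\label{symm}
\int\beta V_i\,g_if=\frac1{8\pi}\iint\frac{f(z)-f(w)}{z-w}\,(\beta V_i)(z)\,(\beta V_i)(w).
\end{equation}
Taking $f=1$, we find
\begin{equation}\label{beta}
B_i(\chi g_i,\beta)=\int V_i\beta\beta_z=o(1).\qquad\text{Also,}\qquad Q_i(\beta)=-8\pi+o(1).
\end{equation}

\emph{First case: $V\not\equiv0$.}
Let $G=a(\chi-\beta)+b\chi g_i$ with $|a|^2+|b|^2=1$.
Fix a closed disc $D\subset X\setminus\cS$ on which $V>0$.
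We apply \eqref{laplace} to $\Phi_i$ with $\phi=b\beta$.
The first two terms are $o(1)$, and so
\[
Q_i(G)\le-\int_DV|a+bg|^2+o(1).
\]
The integral has a positive lower bound that is independent of $a$, $b$ and $\eps$.
By \eqref{beta} we also have $B_i(G,\beta)=o(1)$.
So $Q_i$ is negative definite on the span of $\beta$, $\chi-\beta$ and $\chi g_i$. This is a contradiction.

\emph{Second case: $V\equiv0$.}
Define $\tilde\beta$, $\tilde g_i$ and $\tilde g=2/(z-q)$ in the same way at $q$, and put
\[
G=\chi g_i-g(q)\tilde\beta,\qquad\tilde G=\chi\tilde g_i-\tilde g(p)\beta.
\]
By \eqref{laplace}, with $\phi=\beta$ and $\phi=\tilde\beta$ respectively, we have $Q_i(G)\le o(1)$ and $Q_i(\tilde G)\le o(1)$.
The limit of $G$ vanishes at $q$, and the limit of $\tilde G$ vanishes at $p$.
Together with \eqref{beta}, this shows that the pairings of $G$ and $\tilde G$ with $\beta$ and $\tilde\beta$ are all $o(1)$.

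It remains to compute $B_i(G,\tilde G)$. We have
\[
4\int G_{\bar z}\tilde G_z=\int\beta V_i\tilde G_z+4\int\chi_{\bar z}g_i(\chi\tilde g_i)_z-4g(q)\int\tilde\beta_{\bar z}(\tilde g_i)_z
=8\pi\tilde g_z(p)+o(1).
\]
Here the second integral is $o(1)$ because $g\tilde g$ is bounded and $g\tilde g_z$ is square integrable away from $p$ and $q$.
The third tends to zero because $\tilde\beta$ is radial.
Next, $\int(1-\beta-\tilde\beta)V_iG\tilde G\to0$. Applying \eqref{symm} at $p$ and at $q$ therefore gives
\[
\int V_iG\tilde G=8\pi\tilde g_z(p)+8\pi g_z(q)+o(1).
\]
Thus $B_i(G,\tilde G)=16\pi(p-q)^{-2}+o(1)$.
For a suitable $\lambda$ with $|\lambda|=1$, it follows that
\[
Q_i\big(G+\lambda\overline{\tilde G}\big)\le-32\pi|p-q|^{-2}+o(1).
\]
Together with $\beta$ and $\tilde\beta$, this gives three negative directions, again a contradiction.
\end{proof}

\begin{lemma}\label{small}
There is $\eta_0>0$ such that the following holds.
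If an admissible harmonic map on $D_1$ has a defect measure with $\nu(D_1)\le\eta_0$, then $\mu(D_{\eta_0})\le12\pi$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $\nu_i(D_1)\to0$ and $\mu_i(D_{1/i})>12\pi$.
For $|z|\le1/2$, let $r_i(z)$ be the largest $r\le1/4$ with $\mu_i(z+D_r)\le12\pi$. This is a positive Lipschitz function.
Let $z_i$ minimize $r_i(z)/(\frac12-|z|)$ on $D_{1/2}$. The minimum is at most $2/i$, and $r_i(z)\ge r_i(z_i)/2$ whenever $|z-z_i|\le\frac12(\frac12-|z_i|)$.

We rescale $z_i+D_{r_i(z_i)}$ to the unit disc and obtain an admissible limit on $\IC$.
It has mass at least $12\pi$ on $\bar D_1$, and mass at most $12\pi$ on each open disc of radius $1/2$.
By Lemma \ref{basic}, all its atoms have mass $8\pi$ and $\int V\le8\pi$.
This contradicts Lemma \ref{two}.
\end{proof}

By \eqref{discdefect}, Lemma \ref{small} applies to $\Phi_i$, for large $i$, on a small disc about any atom of an admissible limit. In view of Lemma \ref{basic}, we conclude that
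\begin{equation}\label{atoms}
m_p=8\pi\quad\text{for every atom of every admissible limit.}
\end{equation}

\begin{lemma}\label{annulus}
Let $\Phi_i$ be admissible harmonic maps with defect measures $\nu_i$ on domains exhausting $\IC\setminus\{0\}$. Suppose that $\nu_i\to0$ on compact sets.
Then the $\mu_i$ are locally bounded on $\IC\setminus\{0\}$, and each of their limits has total mass at most $8\pi$.
\end{lemma}

\begin{proof}
The local bound follows from Lemma \ref{small}. Now apply Lemma \ref{basic}, \eqref{atoms} and Lemma \ref{two}.
\end{proof}

\begin{lemma}\label{ring}
There is $\eta\in(0,\frac1{10})$ such that the following holds.
If an admissible harmonic map on $D_1$ has a defect measure with $\nu(D_1\setminus D_\eta)\le\eta$, then $\mu(D_\eta)\le12\pi$.
\end{lemma}

\begin{proof}
Take counterexamples with $\eta_i\to0$ and dilate them by $\eta_i^{-1/2}$.
Then $\mu_i(D_1)>12\pi$, and Lemma \ref{annulus} applies.
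After passing to a subsequence, we can therefore fix $s>r>1/\eta_0$ such that the right hand side of \eqref{discdefect} is at most $\eta_0$ for large $i$.
This provides a new defect measure on all of $D_r$ of mass at most $\eta_0$.
Lemma \ref{small} gives $\mu_i(D_{\eta_0r})\le12\pi$, a contradiction.
\end{proof}

We now make this statement linear in $\nu$. The counting argument is in the spirit of Benjamini and Schramm \cite{BS}.
Put $L=\eta^{-3}+2$.

\begin{lemma}\label{count}
Let $I_0$ be the square of side $1$ centred at the origin.
If an admissible harmonic map on $D_L$ has a defect measure $\nu$ there, then $\mu(I_0)\le C(1+\nu(D_L))$ with a universal constant $C$.
\end{lemma}

\begin{proof}
We use the dyadic squares of side at most $1$ in the grid generated by $I_0$.
Call a dyadic square $I\subset I_0$ \emph{heavy} if $\mu(I)>12\pi$.
If there are $n$ heavy squares, then $I_0$ is a union of at most $1+4n$ squares that are not heavy.
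So it suffices to show that $n\le C\nu(D_L)$.

Let $I$ be heavy, with centre $z$ and side $s=2^{-l}$.
By Lemma \ref{ring}, each of the annuli
\[
\{s\le|w-z|<s\eta^{-1}\},\qquad\{s\eta^{-2}\le|w-z|<s\eta^{-3}\}
\]
has $\nu$-measure greater than $\eta$.
Hence each of them meets a dyadic square of side $s$ whose $\nu$-measure is at least a universal constant $\eta'>0$.

Choose one point in each minimal dyadic square of $\nu$-measure at least $\eta'$, and call the resulting set $Y$.
These squares are disjoint, so $|Y|\le\nu(D_L)/\eta'$.
Since $\nu$ has no atoms, every dyadic square of $\nu$-measure at least $\eta'$ meets $Y$.
Thus $Y$ has two points within distance $Ls$ of $z$ that are at least $2s$ apart.

Choose $Y_0\subset Y_1\subset\dots\subset Y$ such that $Y_j$ is a maximal subset with mutual distances at least $2^{-j}$.
Let $j(y)$ be the first index with $y\in Y_{j(y)}$.
Then $Y_l$ has two distinct points within distance $(L+1)s$ of $z$.
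We assign $I$ to one of them, say $y$, for which $j(y)$ is largest.
Both points lie in $Y_{j(y)}$, so
\[
s\le2^{-j(y)}\le2(L+1)s.
\]
Given $y$, this leaves boundedly many choices for the size and the position of $I$. Hence $n\le C|Y|$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{disc}]
We use Widman's hole filling \cite{Wi}.
Let $\frac12\le r<s\le\frac34$ and $t=(r+s)/2$.
By \eqref{discdefect}, there is a defect measure on $D_t$ of mass at most $\mu(D_s\setminus D_r)+C/(s-r)$.
Cover $D_r$ by grid squares whose side is a small universal multiple of $s-r$, and apply Lemma \ref{count} to each of them.
The enlarged discs lie in $D_t$ and have bounded overlap, so
\[
\mu(D_r)\le C_1\big(\mu(D_s)-\mu(D_r)\big)+C_1(s-r)^{-2}.
\]
With $\vartheta=C_1/(1+C_1)$, this gives $\mu(D_r)\le\vartheta\mu(D_s)+(s-r)^{-2}$.
Choose $q\in(0,1)$ with $q^2>\vartheta$, and iterate along the radii $\frac34-\frac14q^j$.
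Since $\mu(D_{3/4})$ is finite, we obtain
\[
\mu(D_{1/2})\le\frac{16}{(1-q)^2}\sum_{j\ge0}(\vartheta q^{-2})^j.\qedhere
\]
\end{proof}

\section{Necks in long cylinders}\label{sec-neck}

In this section we show that a long collar can be cut at almost no cost, however large its total energy is.
We write $Z(a,b)=(a,b)\times\Sph^1$, with first coordinate $x$.
The exponential map identifies the infinite cylinder with $\IC\setminus\{0\}$, and translations with dilations.

\begin{prop}\label{neck}
For all $\eps,\ell>0$ there is $T$ with the following property. For every admissible harmonic map on $Z(0,T)$, some subcylinder of length $\ell$ has $\mu$-measure at most $\eps$.
\end{prop}

The difficulty is that Proposition \ref{trace} requires trivial holonomy.
We close up the cylinder to a sphere, where the energy density is within a bounded error of being optimal.
A penalized maximization problem then produces an almost harmonic map on a disc, whose energy density is almost the same on a long piece of the cylinder.

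\begin{lemma}\label{penal}
Let $\Sigma$ be a closed surface with a fixed metric. Let $W^0\in\cW_k$ be smooth, let $\delta\colon\Sigma\to(0,\frac14]$ be Lipschitz, and put $\sigma(s)=\sqrt{1+s^2}-1$.
Then the supremum of
\[
\int W-\int\delta\,\sigma(W-W^0)
\]
over $\cW_k$ is approached by continuous potentials $W$ for which there is a $C^2$ map $u\colon\Sigma\to\IR^n$ with
\[
\Delta u+Wu=0,\qquad\big||u|^2-1\big|\le2\delta.
\]
\end{lemma}

\begin{proof}
For $\tau>0$, subtract $\frac\tau2\int(W-W^0)^2$ from the functional.
The new functional is concave and coercive, so it has a maximizer $W=W^0+w$ on $\cW_k$. Let $f_\tau$ be the maximal value.
As $\tau$ decreases to $0$, $f_\tau$ increases to the original supremum, which is finite by Lemma \ref{signed}.
In particular, these maximizers approach that supremum.
Since $f_{\tau/2}-f_\tau\ge\frac\tau4\int w^2$, we have
\begin{equation}\label{gl}
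\tau\int w^2\to0\qquad\text{as }\tau\to0.
\end{equation}
Lemma \ref{multiplier} gives a solution $u$ of $\Delta u+Wu=0$ with
\[
|u|^2=1-\delta\sigma'(w)-\tau w.
\]
This equation determines $w$ as a Lipschitz function of the point and of $|u|^2$.
So $W$ is H\"older continuous and $u$ is $C^2$.

As in \eqref{modulus}, we have $W\ge0$ at a positive maximum of $|u|$, and thus $w\ge-\sup W^0$ there.
Since $|\sigma'|\le1$, it follows that $|u|^2\le2$ for small $\tau$.
Hence $|W|\le C/\tau$ and $|du|\le C/\sqrt\tau$, with $C$ independent of $\tau$.
Suppose that $||u|^2-1|>2\delta$ at some point.
Then $\tau|w|\ge\frac12\min\delta$ on a disc of radius $c\sqrt\tau$, with $c>0$ independent of $\tau$.
For small $\tau$ this contradicts \eqref{gl}.
\end{proof}

\begin{lemma}\label{holonomy}
Let $\Phi_i$ be admissible harmonic maps on $Z(0,T_i)$, where $T_i\to\infty$.
Then suitable translates of a subsequence have an admissible limit on the infinite cylinder whose regular part is the energy density of a harmonic map with trivial holonomy.
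\end{lemma}

\begin{proof}
We drop the index $i$ where possible. Constants do not depend on it.
By Proposition \ref{disc},
\begin{equation}\label{window}
\mu_i(Z(a,a+1))\le C\qquad\text{for }\tfrac12\le a\le T-\tfrac32.
\end{equation}

\emph{Step 1: An almost harmonic map.}
Attach two fixed caps to the cylinder to obtain a sphere, and extend $x$ to the caps by the constants $0$ and $T$.
Let $\chi$ be a smooth cut-off on $Z(1,T-1)$ with $|d\chi|\le2$ that equals $1$ on $Z(2,T-2)$.
Put
\[
W^0=(V_i)_\chi,\qquad k=N_{V_i}(Z(1,T-1)).
\]
Then $W^0\in\cW_k$ by Lemma \ref{cut}, and $\int W^0\ge8\pi k-C$ by \eqref{adm} and \eqref{window}.
On the other hand, every $W\in\cW_k$ satisfies $\int W\le8\pi k$, by Lemma \ref{signed} and Theorem \ref{sphere}.

Let $f(t)$ be the supremum in Lemma \ref{penal} for the weight
\[
\delta_t=\tfrac14\min(1,e^{x-t}).
\]
The function $f$ is non-decreasing and takes values in $[8\pi k-C,8\pi k]$.
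So there is $t\in[T/3,2T/3]$ with $f(t+1)-f(t)\le C/T$.
Choose $W$ and $u$ as in Lemma \ref{penal}, with value at least $f(t)-1/T$.
We use $W$ as a competitor for $f(t+1)$.
Since $\delta_{t+1}\le\delta_t$ everywhere and $\delta_{t+1}=\delta_t/e$ on $\{x\le t\}$, we get
\begin{equation}\label{close}
\int_{\{x\le t\}}\delta_t\,\sigma(W-W^0)\le\frac CT.
\end{equation}
Put $s=t-\frac12\log T$ and fix $R>0$.
On $Z(s-R,s+R)$ the weight $\delta_t$ is comparable to $T^{-1/2}$.
Hence, on this cylinder,
\begin{equation}\label{conv}
W-V_i\to0\ \text{ in }L^1,\qquad|u|\to1\ \text{ uniformly}.
\end{equation}

\emph{Step 2: Its holonomy.}
Cover the disc $\{x\le s+R\}$ by the left cap and by cylinders of length one.
On each piece we test \eqref{modulus}, for the potential $W$, against a cut-off on a slightly larger piece.
We have $|W|\le|W^0|+1+\sigma(W-W^0)$.
So, by \eqref{window}, the energy of $u$ on the piece is at most $C+C\int\sigma(W-W^0)$, where the integral is over the larger piece.
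Summing with the weights $\delta_t$ and using \eqref{close} gives
\[
\int_{\{x\le s+R\}}\delta_t|du|^2\le Ce^RT^{-1/2}+\frac CT\to0.
\]
Consider the connections \eqref{conn} for the map $u/|u|$ and $\rho=|u|$.
By \eqref{curv}, their curvature has operator norm at most $C\delta_t|du|^2$.
For an orthogonal connection on a disc, the holonomy of the boundary differs from the identity by at most the $L^1$ norm of the curvature.
So the holonomies around the circles $\{x=s+a\}$, $|a|\le R$, tend to the identity in norm.

\emph{Step 3: The limit.}
We translate $s$ to $0$ and restore the index, writing $u_i$ and $W_i$.
By \eqref{window}, a subsequence has an admissible limit $V+\sum_{p\in\cS}m_p\delta_p$ on the infinite cylinder $X$.
On a disc $B\Subset X\setminus\cS$, solve $\Delta u_i^B=-V_iu_i$ with $u_i^B=u_i$ on $\partial B$.
These maps are uniformly bounded, and they are locally bounded in $C^{1,1/2}$.
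This follows from the scalar estimates applied to $(u_i^B,v)$ for unit vectors $v$.
By \eqref{conv},
\[
\int_B|d(u_i-u_i^B)|^2=\int_B(W_i-V_i)(u_i,u_i-u_i^B)\to0.
\]
Cover $X\setminus\cS$ by countably many such discs, and choose a countable dense set in each.
Enumerate the resulting pairs of a disc and a point as $(B_l,z_l)$.
For each $i$, embed the target of $u_i$ linearly and isometrically into $\ell^2$, in such a way that $u_i^{B_l}(z_l)$ lies in the span of the first $l$ basis vectors for every $l$.
Along a subsequence all these vectors converge.
By the uniform bounds, the $u_i^B$ then converge locally in $C^1$.

Hence the $u_i$ converge in $H^1_{\mathrm{loc}}(X\setminus\cS,\ell^2)$ to a map $\Phi$ with $|\Phi|=1$ and $\Delta\Phi+V\Phi=0$.
In particular, $|d\Phi|^2=V$.
Since $V$ is locally bounded, $\Phi$ extends across $\cS$ as a Lipschitz weak solution, which is smooth by elliptic regularity.
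For almost every $a$, the connection forms of Step 2 converge along a subsequence in $L^1(\{x=a\})$, in operator norm, to those of $\Phi$.
So their holonomies converge as well, and $\Phi$ has trivial holonomy.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neck}]
Suppose that there are counterexamples with $T_i\to\infty$.
Let $\mu$ be the admissible limit from Lemma \ref{holonomy}, with regular part $V=|d\Phi|^2$.
Every closed subcylinder of length $\ell$ has $\mu$-measure at least $\eps$.
By Lemma \ref{basic}, $\Phi$ is admissible. Together with \eqref{window}, this gives
\[
8\pi N_V(Z(-R-1,R+1))\le\int_{Z(-R,R)}V+C
\]
for all $R>0$.
The powers of $z$ form an orthogonal basis of the Bergman space of an annulus, so
\[
\int_{Z(-R,R)}b_{Z(-R-1,R+1)}=\sum_{n\in\IZ}\frac{\int_{-R}^Re^{2nx}dx}{\int_{-R-1}^{R+1}e^{2nx}dx}\le\sum_{n\in\IZ}e^{-2|n|}<2.
\]
By Proposition \ref{trace}, $\Phi$ has a defect measure on $Z(-R,R)$ whose mass is bounded independently of $R$.
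For $R=j^2$, some subcylinder of length $2j$ has defect at most $C/j$.
We translate its centre to $0$, and denote the translated measures by $\mu^j$.

A subsequence of the $\mu^j$ converges to a measure $\mu'$, which is an admissible limit by a diagonal argument.
By \eqref{atoms}, all atoms of $\mu^j$ have mass $8\pi$, so the atomic parts converge to a purely atomic measure.
By Lemma \ref{annulus}, applied to the translates of $\Phi$, the regular parts converge to a measure of mass at most $8\pi$.
Thus the regular part of $\mu'$ has mass at most $8\pi$.
By \eqref{atoms} and Lemma \ref{two}, the total mass of $\mu'$ is finite.
But $\mu'$ gives mass at least $\eps$ to every closed subcylinder of length $\ell$. This is a contradiction.
\end{proof}

\section{Maximizing high eigenvalues}\label{sec-max}

In this section we prove Theorem \ref{main}.
By \eqref{CE}, the sequence $\Lambda_k(\Sigma)-8\pi k$ is non-decreasing, and it vanishes at $k=0$.
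We study its limit
\[
\cE(\Sigma)=\sup_k\big(\Lambda_k(\Sigma)-8\pi k\big)\in[0,\infty].
\]
By Theorem \ref{sphere} and \eqref{glue},
\begin{equation}\label{super}
\cE(\Sph^2)=0,\qquad\cE(\Sigma_1\#\Sigma_2)\ge\cE(\Sigma_1)+\cE(\Sigma_2).
\end{equation}
The number $\cE$ is positive for the torus, since the square torus has $\bar\lambda_1=4\pi^2>8\pi$.
It is also positive for the Klein bottle $\IR P^2\#\IR P^2$.

\begin{prop}\label{alt}
Let $\Sigma$ be a closed surface other than the sphere. Suppose that $\cE$ is finite for all closed surfaces of larger Euler characteristic.
Then at least one of the following holds.
\begin{itemize}
\item[(i)] There are $k\ge1$ and a maximizer $g$ for $\Lambda_k(\Sigma)$ with $\bar\lambda_k(\Sigma,g)=8\pi k+\cE(\Sigma)$.
\item[(ii)] We have $\Sigma=\Sigma_1\#\Sigma_2$, where neither summand is a sphere, and $\cE(\Sigma)=\cE(\Sigma_1)+\cE(\Sigma_2)$.
\end{itemize}
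\end{prop}

\begin{proof}
Choose integers $k_i\ge1$ and conformal classes $c_i$ with
\[
\Lambda_{k_i}(\Sigma,c_i)-8\pi k_i\to\cE(\Sigma).
\]
We take $k_i\ge1$ as small as possible without changing the left hand side.
Then Theorem \ref{existence} provides a maximizer for $\Lambda_{k_i}(\Sigma,c_i)$.
By Lemmas \ref{signed} and \ref{maxadm}, we obtain admissible harmonic maps whose energy densities satisfy
\[
N_{V_i}(\Sigma)\le k_i,\qquad\int_\Sigma V_i=\Lambda_{k_i}(\Sigma,c_i)\ge8\pi k_i.
\]
Let $h_i\in c_i$ have constant curvature and unit area.
After passing to a subsequence, the injectivity radius of $h_i$ is either bounded below or tends to zero.

In the first case, $\Sigma$ is covered by boundedly many images of $D_{1/2}$ under conformal embeddings of $D_1$.
By Proposition \ref{disc}, the integrals $\int V_i$ are bounded, and hence so are the $k_i$. We may assume that $k_i=k$.
Up to diffeomorphisms, a subsequence of the $h_i$ converges smoothly to a metric $h$.
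This is Mumford's theorem \cite{Mu}, see \cite[Section 2]{MS} for non-orientable surfaces, and it is elementary for non-negative curvature.
If two metrics are $a$-bi-Lipschitz, then the conformal eigenvalues of their classes differ by at most a fixed power of $a$.
Hence $\Lambda_k(\Sigma,[h])-8\pi k=\cE(\Sigma)$.
We decrease $k$ once more as far as possible and apply Theorem \ref{existence}. This gives (i).

In the second case, $(\Sigma,c_i)$ contains conformal copies of $Z(0,T_i)$ with $T_i\to\infty$, whose cross sections do not bound discs.
For hyperbolic surfaces this follows from the collar lemma \cite{Bu}.
If the short geodesic is one-sided, we use its M\"obius collar, see \cite[Section 3]{MS}, with the geodesic removed.
For flat tori and Klein bottles the cylinders can be read off from a fundamental domain.

By Proposition \ref{neck}, there are subcylinders whose lengths tend to infinity and on which $\int V_i\to0$.
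Let $\chi_i$ be a cut-off that vanishes near the central circle of this subcylinder, equals $1$ outside the subcylinder, and satisfies $\int|d\chi_i|^2\to0$.
We cut $\Sigma$ along the central circle and close the two new boundary circles by discs.
We may assume that the topological type of the result does not depend on $i$.

Suppose that the result is a connected surface $\Sigma_1$.
Lemma \ref{cut}, applied on $\Sigma_1$, gives $\int V_i\le\Lambda_{k_i}(\Sigma_1)+o(1)$. Hence $\cE(\Sigma)\le\cE(\Sigma_1)<\infty$.
But $\Sigma$ is the connected sum of $\Sigma_1$ with a torus or a Klein bottle, so this contradicts \eqref{super}.

The result therefore has two components $\Sigma_1$ and $\Sigma_2$. Neither is a sphere, and $\Sigma=\Sigma_1\#\Sigma_2$.
The indices $n_1,n_2$ of $V_i$ on the two sides of the circle satisfy $n_1+n_2\le k_i$.
By Lemma \ref{cut},
\[
\int_\Sigma V_i\le\Lambda_{n_1}(\Sigma_1)+\Lambda_{n_2}(\Sigma_2)+o(1)\le8\pi k_i+\cE(\Sigma_1)+\cE(\Sigma_2)+o(1).
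\]
Together with \eqref{super}, this gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The sphere is covered by Theorem \ref{sphere}.
For any other surface we apply Proposition \ref{alt} inductively, in order of decreasing Euler characteristic.
It shows that $\cE(\Sigma)$ is finite. It also gives a decomposition $\Sigma=\Sigma_1\#\dots\#\Sigma_s$ into surfaces other than the sphere, and maximizers $g_j$ for $\Lambda_{k_j}(\Sigma_j)$, such that
\[
\cE(\Sigma)=\sum_{j=1}^s\big(\bar\lambda_{k_j}(\Sigma_j,g_j)-8\pi k_j\big).
\]
For $k\ge k_0=k_1+\dots+k_s$, the inequalities \eqref{glue} and \eqref{CE} give
\[
\Lambda_k(\Sigma)\ge\sum_{j=1}^s\bar\lambda_{k_j}(\Sigma_j,g_j)+8\pi(k-k_0)=8\pi k+\cE(\Sigma).
\]
The opposite inequality holds by the definition of $\cE(\Sigma)$.
\end{proof}

\appendix

\section{Limits of energy densities}\label{app}

The following statement is standard for a fixed target, see \cite{Sc,Pa}.
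We include the argument because our targets have unbounded, or infinite, dimension.

\begin{lemma}\label{limit}
Let $X\subset\IC$ be a domain. Let $\Phi_i$ be harmonic maps whose domains contain each compact subset of $X$ for large $i$, and whose measures $\mu_i$ are locally bounded on $X$.
Then a subsequence of the $\mu_i$ converges weakly to $V+\sum_{p\in\cS}m_p\delta_p$, where $\cS$ is closed and discrete in $X$, $m_p>0$, and the following hold.
\begin{itemize}
\item[(i)] On compact subsets of $X\setminus\cS$, all derivatives of $\Phi_i$ are bounded and $V_i\to V$ smoothly.
\item[(ii)] Either $V\equiv0$, or the zero set of $V$ in $X\setminus\cS$ is polar. In the latter case it has measure zero and its complement in $X\setminus\cS$ is connected.
\item[(iii)] $V$ is bounded near each point of $\cS$.
\end{itemize}
\end{lemma}

\begin{proof}
For any harmonic map we have $V_z=4(\Phi_{zz},\Phi_{\bar z})$ and $\Delta V=16|\Phi_{zz}|^2-V^2$. Hence
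\begin{equation}\label{bochner}
\Delta V\ge-V^2,\qquad\Delta\log(V+\eps)\ge-V\quad\text{for }\eps>0.
\end{equation}
The first inequality alone implies the small energy estimate \cite{Sc}: there are universal constants $\eps_0,C>0$ such that
\[
\sup_{D_{r/2}}V\le Cr^{-2}\int_{D_r}V\qquad\text{whenever }\int_{D_r}V\le\eps_0.
\]
Let $\cS$ be the set of points at which the weak limit has an atom of mass at least $\eps_0$.
Away from $\cS$, the gradients $d\Phi_i$ are locally bounded.
We apply the scalar Schauder estimates to $(\Phi_i,v)$ for unit vectors $v$ and bootstrap. This gives (i).

By (i), the limit $V$ satisfies \eqref{bochner} on the connected set $X\setminus\cS$.
So locally $\log V+C|z|^2$ is subharmonic or identically $-\infty$. This gives (ii).

For (iii) we may assume that $V\not\equiv0$.
Write $z=p+e^{-t+i\theta}$ and $v_i=|z-p|^2V_i$.
The function $(\partial_z\Phi_i,\partial_z\Phi_i)$ is holomorphic on a disc about $p$. Therefore
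\[
y_i(t)^2:=\int|\partial_\theta\Phi_i|^2d\theta=\frac12\int v_i\,d\theta.
\]
Where $y_i>0$, the equation and Wirtinger's inequality give
\[
y_iy_i''\ge\int|\partial_\theta^2\Phi_i|^2-v_i|\partial_\theta\Phi_i|^2\,d\theta\ge\big(1-\sup_\theta v_i\big)y_i^2.
\]
The limits $v$ and $y>0$ thus satisfy $y''\ge(1-\sup_\theta v)y$ for large $t$.
Since $V$ is integrable near $p$, the small energy estimate gives
\[
\sup_\theta v(t,\theta)\le C\int_{t-1}^{t+1}y^2\to0\qquad\text{as }t\to\infty.
\]
So $y$ is bounded and $y''\ge y/4$ for large $t$. Hence $y\le Ce^{-t/2}$.
This improves the differential inequality to $y''\ge y-C'e^{-3t/2}$.
The bounded function $\tilde y=y+C'e^{-3t/2}$ then satisfies $\tilde y''\ge\tilde y$, so that $y\le Ce^{-t}$.
Thus $v\le Ce^{-2t}$, which means that $V$ is bounded near $p$.
\end{proof}

\begin{thebibliography}{KNPP2}

\bibitem[BS]{BS} I. Benjamini, O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).

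\bibitem[BeS]{BeS} S. Bergman, M. Schiffer, \emph{Kernel functions and conformal mapping}, Compositio Math. 8 (1951).

\bibitem[Bo]{Bo} M. E. Bogovski\u\i, \emph{Solution of the first boundary value problem for an equation of continuity of an incompressible medium}, Dokl. Akad. Nauk SSSR 248 (1979).

\bibitem[Bu]{Bu} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem[CE]{CE} B. Colbois, A. El Soufi, \emph{Extremal eigenvalues of the Laplacian in a conformal class of metrics: the `conformal spectrum'}, Ann. Global Anal. Geom. 24 (2003).

\bibitem[Ej]{Ej} N. Ejiri, \emph{The boundary of the space of full harmonic maps of $S^2$ into $S^{2m}(1)$ and extra eigenfunctions}, Japan. J. Math. 24 (1998).

\bibitem[EI]{EI} A. El Soufi, S. Ilias, \emph{Laplacian eigenvalue functionals and metric deformations on compact manifolds}, J. Geom. Phys. 58 (2008).

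\bibitem[GNS]{GNS} A. Grigor'yan, N. Nadirashvili, Y. Sire, \emph{A lower bound for the number of negative eigenvalues of Schr\"odinger operators}, J. Differential Geom. 102 (2016).

\bibitem[He]{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970).

\bibitem[KLO]{KLO} C.-Y. Kao, R. Lai, B. Osting, \emph{Maximization of Laplace--Beltrami eigenvalues on closed Riemannian surfaces}, ESAIM Control Optim. Calc. Var. 23 (2017).

\bibitem[Ka]{Ka} M. Karpukhin, \emph{Index of minimal spheres and isoperimetric eigenvalue inequalities}, Invent. Math. 223 (2021).

\bibitem[KM]{KM} M. Karpukhin, V. Medvedev, \emph{On the Friedlander--Nadirashvili invariants of surfaces}, Math. Ann. 379 (2021).

\bibitem[KNPP1]{KNPP1} M. Karpukhin, N. Nadirashvili, A. V. Penskoi, I. Polterovich, \emph{An isoperimetric inequality for Laplace eigenvalues on the sphere}, J. Differential Geom. 118 (2021).

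\bibitem[KNPP2]{KNPP2} M. Karpukhin, N. Nadirashvili, A. V. Penskoi, I. Polterovich, \emph{Conformally maximal metrics for Laplace eigenvalues on surfaces}, Surveys in Differential Geometry 24, arXiv:2003.02871.

\bibitem[KPS]{KPS} M. Karpukhin, R. Petrides, D. Stern, \emph{Existence of metrics maximizing the first Laplace eigenvalue on closed surfaces}, arXiv:2505.05293.

\bibitem[KS]{KS} M. Karpukhin, D. Stern, \emph{Min-max harmonic maps and a new characterization of conformal eigenvalues}, J. Eur. Math. Soc. 26 (2024).

\bibitem[Ko]{Ko} N. Korevaar, \emph{Upper bounds for eigenvalues of conformal metrics}, J. Differential Geom. 37 (1993).

\bibitem[MS]{MS} H. Matthiesen, A. Siffert, \emph{Existence of metrics maximizing the first eigenvalue on non-orientable surfaces}, J. Spectr. Theory 11 (2021).

\bibitem[Mu]{Mu} D. Mumford, \emph{A remark on Mahler's compactness theorem}, Proc. Amer. Math. Soc. 28 (1971).

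\bibitem[Na]{Na} N. Nadirashvili, \emph{Berger's isoperimetric problem and minimal immersions of surfaces}, Geom. Funct. Anal. 6 (1996).

\bibitem[NS]{NS} N. Nadirashvili, Y. Sire, \emph{Maximization of higher order eigenvalues and applications}, Mosc. Math. J. 15 (2015).

\bibitem[Pa]{Pa} T. H. Parker, \emph{Bubble tree convergence for harmonic maps}, J. Differential Geom. 44 (1996).

\bibitem[Pe1]{Pe1} R. Petrides, \emph{Existence and regularity of maximal metrics for the first Laplace eigenvalue on surfaces}, Geom. Funct. Anal. 24 (2014).

\bibitem[Pe2]{Pe2} R. Petrides, \emph{On the existence of metrics which maximize Laplace eigenvalues on surfaces}, Int. Math. Res. Not. (2018).

\bibitem[Pe3]{Pe3} R. Petrides, \emph{Geometric spectral optimization on surfaces}, preprint (2024).

\bibitem[Pi]{Pi} A. Pigazzini, \emph{The Kao--Lai--Osting conjecture for the second Laplace eigenvalue on Riemannian two-tori}, arXiv:2611.31024.

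\bibitem[Sc]{Sc} R. Schoen, \emph{Analytic aspects of the harmonic map problem}, in: Seminar on nonlinear partial differential equations, Springer, 1984.

\bibitem[Se]{Se} G. Segal, \emph{Loop groups and harmonic maps}, in: Advances in homotopy theory, Cambridge Univ. Press, 1989.

\bibitem[Uh]{Uh} K. Uhlenbeck, \emph{Harmonic maps into Lie groups (classical solutions of the chiral model)}, J. Differential Geom. 30 (1989).

\bibitem[Wi]{Wi} K.-O. Widman, \emph{H\"older continuity of solutions of elliptic systems}, Manuscripta Math. 5 (1971).

\bibitem[YY]{YY} P. C. Yang, S.-T. Yau, \emph{Eigenvalues of the Laplacian of compact Riemann surfaces and minimal submanifolds}, Ann. Scuola Norm. Sup. Pisa 7 (1980).

\end{thebibliography}

\end{document}
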